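# Global regularity and scattering for energy-supercritical defocusing Hartree equations with large radial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing Hartree equation $i\partial_tu+\Delta u=(|x|^{-\gamma}*|u|^2)u$ on $\mathbb R^d$, which is energy-supercritical for $\gamma>4$. For every $\gamma>2$ and every $d$ above an explicit threshold, we prove that all radial data in the critical Sobolev space give global solutions that scatter. No smallness and no a priori bound is assumed. The range includes $\gamma=5$ in all dimensions $d\ge13$, and the critical regularity can be arbitrarily far above that of the energy. The theorem also holds for half-wave and fractional dispersion. The proof rests on a new nonnegative monotone quantity at the critical regularity.

## 1. Introduction

Let $1\le\alpha\le2$, $2<\gamma<d$ and $V(x)=|x|^{-\gamma}$. We consider

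$$i\partial_tu=|\nabla|^\alpha u+(V*|u|^2)u,\qquad u(0)=u_0,\qquad x\in\mathbb R^d. \tag{1.1}$$

This is the Hartree equation for $\alpha=2$ and the half-wave Hartree equation for $\alpha=1$. Its scaling preserves the norm of $\dot H^\sigma$, where

$$\sigma=\frac{\gamma-\alpha}{2}.$$

The conserved energy controls $\dot H^{\alpha/2}$. Thus (1.1) is *energy-supercritical* when $\gamma>2\alpha$.

### Previous results

For the cubic convolution nonlinearity, the large data theory has stopped at the energy-critical exponent. Miao, Zhang and Zheng [17] proved scattering for the energy-critical wave equation with this nonlinearity. For (1.1) with $\alpha=2$, scattering is known in the following cases:

- in $H^1$ for $2<\gamma<4$, by Ginibre–Velo [7] and Nakanishi [18];
- in $\dot H^1$ for $\gamma=4$, by Miao–Xu–Zhao [16];
- in $L^2$ at the endpoint $\gamma=2$, by Ma–Miao–Rosenzweig–Zheng [14].

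For $\gamma>4$ I know of no global result covering all smooth radial data.

Bourgain [2] conjectured global regularity and scattering for defocusing supercritical Schrödinger and wave equations with power nonlinearities. The known positive results assume that the critical norm stays bounded [10, 11], treat special classes of large data [1], or allow only a supercriticality that is logarithmic [22] or small depending on the data [5]. There is also Struwe's theorem [21] for an exponential nonlinearity in two dimensions.

The conjecture itself is false. Blow-up for the Schrödinger equation was found by Merle–Raphaël–Rodnianski–Szeftel [15], and in dimensions three and four by Buck–Carballeira–Gómez-Serrano–Shi [3]. Both constructions use smooth radial data. Blow-up for the real-valued wave equation was found by Cadiot–Ionescu–Palasek [4].

### New results

We show that the Hartree nonlinearity behaves in the opposite way in high dimensions. Throughout the paper we assume

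$$1\le\alpha\le2,\quad \gamma>2,\quad n:=\max\{2,\lceil\gamma-\alpha\rceil\},\quad d\ge 2+n+\max\Big\{\gamma+n,\ \frac{n\gamma}{4}\Big\}. \tag{H}$$

Put $S(t)=e^{-it|\nabla|^\alpha}$ and

$$\|f\|_V^2=\sup_x\,(V*|f|^2)(x).$$

A *solution* on an interval $I$ is a function $u\in C(I;\dot H^\sigma)$ that satisfies Duhamel's formula and has $\|u(t)\|_V\in L^2_{\rm loc}(I)$. The last condition is automatic if $u\in C(I;\dot H^{\gamma/2})$, by Hardy's inequality.

**Theorem 1.** *Assume (H). Every radial $u_0\in\dot H^\sigma(\mathbb R^d)$ gives a unique global radial solution of (1.1). It depends locally Lipschitz continuously on $u_0$, uniformly in time, and has the following properties.*

1. *With $C=C(d,\gamma,\alpha)$,*
$$\int_{\mathbb R}\big\|V*|u(t)|^2\big\|_{L^\infty}\,dt\le C\|u_0\|_{\dot H^\sigma}^2 .$$
2. *If $s\ge0$ and $\|u_0\|_{\dot H^s}<\infty$, in particular if $s=\sigma$, then*
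$$\sup_{t\in\mathbb R}\|u(t)\|_{\dot H^s}\le \exp\big(C_s\|u_0\|^2_{\dot H^\sigma}\big)\,\|u_0\|_{\dot H^s}.$$
*Hence radial Schwartz data give global smooth solutions.*
3. *There are $u_\pm$ such that $\|u(t)-S(t)u_\pm\|_{\dot H^s}\to0$ as $t\to\pm\infty$, for all such $s$. The maps $u_0\mapsto u_\pm$ are bijections of $\dot H^\sigma_{\rm rad}$.*

Some energy-supercritical cases allowed by (H) are listed below.

| Dispersion | $\gamma$ | Energy level | Critical space | Dimensions |
|---|---|---|---|---|
| Schrödinger | 5 | $\dot H^1$ | $\dot H^{3/2}$ | $d\ge13$ |
| Schrödinger | 6 | $\dot H^1$ | $\dot H^{2}$ | $d\ge16$ |
| Schrödinger | 10 | $\dot H^1$ | $\dot H^{4}$ | $d\ge30$ |
| half-wave | 3 | $\dot H^{1/2}$ | $\dot H^{1}$ | $d\ge9$ |
| half-wave | 4 | $\dot H^{1/2}$ | $\dot H^{3/2}$ | $d\ge12$ |

To my knowledge, these are the first scale-invariant and translation-invariant energy-supercritical nonlinear Schrödinger equations for which all smooth radial solutions are shown to be global. The theorem also gives unconditional scattering in the critical space for $\alpha=2$ and $2<\gamma<4$, where again no conservation law has the critical scaling.

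For the Schrödinger equation, symmetry is needed only in a number of variables that depends on $\gamma$ alone.

**Theorem 2.** *Assume (H) with $\alpha=2$. Let $\ell\ge0$ and consider (1.1) on $\mathbb R^d\times\mathbb R^\ell$.*

*(a) Theorem 1 holds for the data in $\dot H^\sigma(\mathbb R^{d+\ell})$ that are radial in the first $d$ variables, with arbitrary dependence on the other $\ell$.*

*(b) This subspace has an open neighbourhood in $\dot H^\sigma(\mathbb R^{d+\ell})$ in which all data, symmetric or not, give global solutions that scatter.*

Both theorems come from a linear estimate. We call $\Phi$ a *radial Riesz potential* if $\Phi=V*\rho$ on $\mathbb R^d$, where $\rho\ge0$ is radial and $\int|y|^{-\gamma}\rho(y)\,dy<\infty$.

**Theorem 3.** *Assume (H). Let $u\in C([0,T];\dot H^\sigma_{\rm rad})$ solve $i\partial_tu=|\nabla|^\alpha u+\Phi u$. Suppose that $\Phi(t)$ is a radial Riesz potential for almost every $t$, and that $\Phi u\in L^1([0,T];\dot H^\sigma)$. Then*

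$$\int_0^T\!\!\int_{\mathbb R^d}\frac{|u(t,x)|^2}{|x|^\gamma}\,dx\,dt\le C(d,\gamma,\alpha)\,\|u(0)\|_{\dot H^\sigma}^2 .$$

The constant does not depend on the size of $\Phi$ or on how it varies in time. Unlike the usual Morawetz inequalities, the right side involves only the initial data.

We do not claim that (H) is optimal. Low dimensions, the Coulomb kernel $\gamma=d-2$, general nonsymmetric data and the supercritical second-order wave equation are not covered.

### The idea

The Morawetz estimate of [17] bounds $\iint|u|^2|x|^{-3}$, because the convolution term has a favourable sign. We look for a functional with the same feature at any prescribed regularity.

A classical particle in a radial, repulsive, time-dependent field can gain any amount of energy, but it never gains inward momentum. Let $r$ be its radius, $p$ its radial momentum and $L$ its angular momentum, and put $a=-rp$. Then

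$$\sqrt{p^2+L^2/r^2}-p=r^{-1}\big(a+\sqrt{a^2+L^2}\big)$$

is nonnegative and nonincreasing, and so is each of its positive powers. We quantize a modification of the power $2\sigma$, replacing $a$ by the generator of dilations. The potential is arbitrarily large, so its commutator with this operator must have a sign exactly, with no error term. We obtain this sign by factoring the kernel of the commutator and applying the Schur product theorem.

Soffer [19] used bounded analytic functions of the dilation generator to obtain monotone quantities for analytic repulsive potentials. The positivity of commutators $i[f(P),g(Q)]$ is the Howland–Kato problem, and its reduction to a divided-difference kernel is standard there [8, 6]. Kato's criterion does not apply here, since our weight is unbounded and our potentials need not be analytic.

## 2. The monotone quantity

Implicit constants may depend on $d,\gamma,\alpha$. We write $\langle a\rangle=(1+a^2)^{1/2}$ and use the unitary Fourier transform. We regard $\dot H^\sigma$ as a subspace of $L^{2d/(d-2\sigma)}$. Set

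$$q=2\sigma,\qquad L=\frac{n(\gamma+2)}4,\qquad m=\frac{d-\gamma}2,\qquad \mu=\frac12\sqrt{(d-2)^2-q^2}.$$

Hypothesis (H) gives

$$0<q\le n<L,\qquad m\ge n+1,\qquad 4\mu^2>L^2+1. \tag{2.1}$$

For the last inequality, note that $d-2\ge L+n/2$. Hence $(d-2)^2\ge L^2+Ln+n^2/4>L^2+q^2+1$.

### The Mellin transform

Let $\mathcal Fv(a)=(2\pi)^{-1/2}\int_{\mathbb R} e^{ias}v(s)\,ds$. For radial $f$ and $|\lambda|<d/2$ define

$$f_\lambda(s)=|\mathbb S^{d-1}|^{1/2}e^{(d/2-\lambda)s}f(e^s),\qquad M_\lambda f=\mathcal Ff_\lambda .$$

By Plancherel's theorem,

$$\|M_\lambda f\|_{L^2(\mathbb R)}=\big\||x|^{-\lambda}f\big\|_{L^2(\mathbb R^d)}. \tag{2.2}$$

Let $\mathcal D$ be the space of radial $f$ with $\hat f\in C_c^\infty(\mathbb R^d\setminus\{0\})$. It is dense in $\dot H^\sigma_{\rm rad}$. For $f\in\mathcal D$ put

$$p_f(w)=(2\pi|\mathbb S^{d-1}|)^{-1/2}\int|\xi|^{w-d/2}\hat f(\xi)\,d\xi .$$

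This function is entire and decays rapidly in vertical strips. It satisfies

$$p_{|\nabla|^\alpha f}(w)=p_f(w+\alpha),\qquad \int_{\mathbb R}|p_f(\lambda-ia)|^2\,da=\|f\|_{\dot H^\lambda}^2 .$$

For $|\operatorname{Re}w|<d/2$, the Fourier transform of $|x|^{-d/2-w}$ is $\kappa(w)|\xi|^{w-d/2}$ (see [20, Ch. V, §1]), where

$$\kappa(w)=2^{-w}\,\frac{\Gamma(d/4-w/2)}{\Gamma(d/4+w/2)}.$$

Therefore

$$M_\lambda f(a)=\kappa(\lambda-ia)\,p_f(\lambda-ia),\qquad |\kappa(\lambda-ia)|\sim\langle a\rangle^{-\lambda}. \tag{2.3}$$

The second relation follows from Stirling's formula, locally uniformly in $|\lambda|<d/2$. By density and Hardy's inequality,

$$\int\langle a\rangle^{q}|M_\sigma f(a)|^2\,da\sim\|f\|_{\dot H^\sigma}^2\qquad\text{for all } f\in\dot H^\sigma_{\rm rad}. \tag{2.4}$$

### The weight

For $|\operatorname{Im}z|<L$ define

$$X(z)=\exp\Big(\operatorname{arcsinh}\frac{z-\mu}{L}\Big)=\frac{z-\mu+\sqrt{(z-\mu)^2+L^2}}{L}.$$

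Write $X(a+ih)=e^{\tau+i\vartheta}$ with $|\vartheta|<\pi/2$. Then

$$L\sinh\tau\cos\vartheta=a-\mu,\qquad L\cosh\tau\sin\vartheta=h. \tag{2.5}$$

If $|h|\le1$, then $|\vartheta|\le\frac\pi2|\sin\vartheta|\le\frac{\pi}{2L}<\frac{\pi}{2n}$. So $\operatorname{Re}X^n>0$ on the strip $\Sigma=\{|\operatorname{Im}z|\le1\}$. On $\Sigma$ we also have $|X(a+ih)|\sim\langle a\rangle^{\pm1}$ for $\pm a\ge0$.

For a small $\varepsilon>0$, to be fixed in Lemma 4, set

$$F(z)=\big(\varepsilon+X(z)^n\big)^{q/n}.$$

This function is holomorphic near $\Sigma$ and positive on $\mathbb R$. On $\Sigma$, with constants depending on $\varepsilon$,

$$|F(a+ih)|\sim\langle a\rangle^q\quad(a\ge0),\qquad |F(a+ih)|\sim1\quad(a\le0). \tag{2.6}$$

Define

$$Q(f_1,f_2)=\int_{\mathbb R}F(a)\,\overline{M_\sigma f_1(a)}\,M_\sigma f_2(a)\,da .$$

By (2.4) and (2.6), $Q$ is a bounded nonnegative Hermitian form on $\dot H^\sigma_{\rm rad}$. The region $a>0$ corresponds to incoming waves. Along the equation of Theorem 3 we have, formally,

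$$\frac{d}{dt}Q(u,u)=2\operatorname{Im}Q(u,|\nabla|^\alpha u)+2\operatorname{Im}Q(u,\Phi u).$$

The next two sections show that both terms are nonpositive.

## 3. The dispersive term

Put

$$g(z)=F(z)\,\kappa(\sigma-iz)\,\kappa(\sigma+iz).$$

Since $\sigma+1<d/2$, this function is holomorphic near $\Sigma$. It is real on $\mathbb R$, and it is bounded on $\Sigma$ by (2.3) and (2.6).

**Lemma 4.** *If $\varepsilon>0$ is small enough, then $\operatorname{Im}g(a+i\alpha/2)\gtrsim\langle a\rangle^{-\gamma}$ for all $a\in\mathbb R$.*

*Proof.* We first work on the line $\operatorname{Im}z=1$. The functional equation of $\Gamma$ gives

$$\kappa(w-1)=\big((d/2-1)^2-w^2\big)\,\kappa(w+1).$$

Taking $w=\sigma+ia$, we get

$$g(a+i)=F(a+i)\,|\kappa(\sigma+1+ia)|^2\,(a^2+\mu^2-iqa).$$

Thus $|g(a+i)|\sim1$ for $a\ge0$, and $|g(a+i)|\sim\langle a\rangle^{-q}$ for $a\le0$. The argument of $g(a+i)$ is

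$$\Theta(a)=\arg F(a+i)-\arctan\frac{qa}{a^2+\mu^2}.$$

By (2.5), $X(a+i)^n$ lies in the open first quadrant. Hence $0<\arg F(a+i)<\pi/2$ and $\sup\Theta<\pi$. For $a\le0$ both contributions to $\Theta$ are nonnegative, and the first is positive and continuous. So $\Theta(a)\gtrsim\langle a\rangle^{-1}$ for $a\le0$.

Now let $a\ge0$. Until $\varepsilon$ is fixed, the constants below do not depend on it. Since $|\sinh\tau|\le|\sinh(\tau+i\vartheta)|$, we have

$$L^2\cosh^2\tau\le R^2,\qquad R:=\sqrt{(a-\mu)^2+L^2+1}.$$

So (2.5) gives $\vartheta\ge\sin\vartheta\ge1/R$. By (2.1),

$$(a^2+\mu^2)^2-a^2R^2=\mu(a-\mu)^2(2a+\mu)+(4\mu^2-L^2-1)a^2\gtrsim\langle a\rangle^3 .$$

Dividing by $R(a^2+\mu^2)(a^2+\mu^2+aR)\sim\langle a\rangle^5$, we obtain

$$\vartheta-\frac{a}{a^2+\mu^2}\ge\frac1R-\frac a{a^2+\mu^2}\ge c\langle a\rangle^{-2}.$$

We have $|\arg(1+w)|\le|w|$ when $\operatorname{Re}w\ge0$. Since $n\ge2$, it follows that

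$$\arg F(a+i)=q\vartheta+\frac qn\arg(1+\varepsilon X^{-n})\ge q\vartheta-C\varepsilon\langle a\rangle^{-2}.$$

Using $\arctan y\le y$ for $y\ge0$, we find $\Theta(a)\ge(qc-C\varepsilon)\langle a\rangle^{-2}$. Fix $\varepsilon=qc/(2C)$.

We have shown that $\operatorname{Im}g(a+i)\gtrsim\langle a\rangle^{-2}$ for $a\ge0$, and $\operatorname{Im}g(a+i)\gtrsim\langle a\rangle^{-q-1}$ for $a\le0$. Since $\gamma\ge\max\{2,q+1\}$,

$$\operatorname{Im}g(a+i)\gtrsim\langle a\rangle^{-\gamma}.$$

This proves the lemma for $\alpha=2$. Otherwise let $h=\alpha/2\in(0,1)$. The function $\operatorname{Im}g$ is bounded and harmonic on $\Sigma$ and vanishes on $\mathbb R$. The Poisson formula for the strip $0<\operatorname{Im}z<1$ gives

$$\operatorname{Im}g(a+ih)=\int_{\mathbb R}\frac{\sin\pi h}{2(\cosh\pi b+\cos\pi h)}\,\operatorname{Im}g(a-b+i)\,db .$$

The integrand is positive, and the part $|b|\le1$ gives the required bound. ∎

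**Proposition 5.** *There is $c_0>0$ such that, for all $f\in\mathcal D$,*

$$2\operatorname{Im}Q(f,|\nabla|^\alpha f)\le-c_0\int\frac{|f|^2}{|x|^\gamma}\,dx .$$

*Proof.* Let $p_f^*(w)=\overline{p_f(\bar w)}$, which is entire. By (2.3),

$$Q(f,|\nabla|^\alpha f)=\int_{\mathbb R} g(a)\,p_f^*(\sigma+ia)\,p_f(\sigma+\alpha-ia)\,da .$$

Shift the contour to $\mathbb R-i\alpha/2$. Since $\sigma+\alpha/2=\gamma/2$, the integral becomes

$$\int_{\mathbb R} g(a-i\alpha/2)\,|p_f(\gamma/2-ia)|^2\,da .$$

Now $g(a-i\alpha/2)=\overline{g(a+i\alpha/2)}$. By Lemma 4 and (2.3), the imaginary part of the integral is at most $-c\|M_{\gamma/2}f\|_2^2$. Apply (2.2). ∎

## 4. The potential term

A kernel $K$ on $\mathbb R\times\mathbb R$ is called *positive* if $\sum_{i,j}\bar z_iz_jK(a_i,a_j)\ge0$ for all finite families $a_j\in\mathbb R$, $z_j\in\mathbb C$. We use three standard facts.

- Kernels of the form $\overline{h(a)}h(b)$ are positive.
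- Integrals of positive kernels against nonnegative measures are positive.
- Pointwise products of positive kernels are positive (the Schur product theorem).

A function $k$ is *positive definite* if $k(a-b)$ is a positive kernel. Fourier transforms of finite nonnegative measures are positive definite.

For $1\le j\le n$ set $b_j=\gamma+2j-2$ and

$$\psi_j(s)=\begin{cases}e^{2js},&s\le0,\\ e^{-b_js},&s\ge0,\end{cases}\qquad k_j(t)=\int e^{its}\psi_j(s)\,ds=\frac{2j+b_j}{(2j+it)(b_j-it)}.$$

Each $\psi_j$ is Lipschitz. Since $\gamma>2$, it satisfies $|\psi_j'|\le b_j\psi_j$ almost everywhere.

### Factoring the potential

**Lemma 6.** *Let $\Phi=V*\rho$ be a radial Riesz potential, and let $\phi(s)=\Phi(e^s)$. Then $\phi\in C^1$, $\phi'\le0$, $\phi'\in L^1$, and*

$$\sup\Phi=\int|y|^{-\gamma}\rho(y)\,dy. \tag{4.1}$$

*Moreover, $k_\Phi(t):=-\int e^{its}\phi'(s)\,ds$ is the product of $k_1(t)\cdots k_n(t)$ and a positive definite function.*

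*Proof.* Let $U(r)$ be the mean of $|re_1-\omega|^{-\gamma}$ over $\omega\in\mathbb S^{d-1}$, and let $\phi_0(s)=U(e^s)$. Since $\gamma+1<d-1$, we have $U\in C^1([0,\infty))$. Also $U(0)=1$, and $U=O(r^{-\gamma})$ and $U'=O(r^{-\gamma-1})$ at infinity.

The composition formula for Riesz kernels [13, §5.10] gives, for $0<z<\gamma$,

$$\int e^{zs}\phi_0(s)\,ds=\frac1{|\mathbb S^{d-1}|}\int_{\mathbb R^d}\frac{|x|^{z-d}}{|x-e_1|^{\gamma}}\,dx=c\,\frac{\Gamma(z/2)\,\Gamma((\gamma-z)/2)}{\Gamma(m+z/2)\,\Gamma((d-z)/2)},$$

where $c>0$ does not depend on $z$. Integrate by parts and continue analytically to $-1<\operatorname{Re}z<\gamma$. With $\zeta=it/2$, the result is

$$-\int e^{its}\phi_0'(s)\,ds=2c\,\frac{\Gamma(1+\zeta)}{\Gamma(m+\zeta)}\,\frac{\Gamma(\gamma/2-\zeta)}{\Gamma(\gamma/2+m-\zeta)}.$$

Apply the functional equation $n$ times to each numerator. For some $c'>0$, the right side becomes

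$$c'\,k_1(t)\cdots k_n(t)\cdot\frac{\Gamma(n+1+\zeta)}{\Gamma(m+\zeta)}\cdot\frac{\Gamma(\gamma/2+n-\zeta)}{\Gamma(\gamma/2+m-\zeta)}. \tag{4.2}$$

For $0<A<B$, the Beta integral reads

$$\frac{\Gamma(A\pm\zeta)}{\Gamma(B\pm\zeta)}=\frac1{\Gamma(B-A)}\int_0^1r^{\pm it/2}\,r^{A-1}(1-r)^{B-A-1}\,dr .$$

For $A=B$ the quotient is $1$. Since $m\ge n+1$, every factor in (4.2) is the Fourier transform of a finite nonnegative measure. In particular $\phi_0'\le0$, and so $0\le\phi_0\le1$.

Finally, because $\rho$ is radial,

$$\phi(s)=\int\phi_0(s-\log|y|)\,|y|^{-\gamma}\rho(y)\,dy .$$

Thus $\phi$ is the convolution of $\phi_0$ with a nonnegative measure of total mass $\Phi(0)$. All the assertions follow. ∎

### Factoring the weight

In this subsection $a,b\in\mathbb R$, and we abbreviate $X=X(a)$, $Y=X(b)$. These are positive numbers, and

$$a-b=\frac L2\,(X-X^{-1}-Y+Y^{-1}). \tag{4.3}$$

The kernel

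$$\mathcal C(a,b)=\frac1{X+X^{-1}+Y+Y^{-1}}=\int_0^\infty e^{-r(X+X^{-1})}e^{-r(Y+Y^{-1})}\,dr$$

is positive. The next lemma shows that each $k_j$ can compensate for one factor that is linear in $X$ and $Y$.

**Lemma 7.** *If $b_j\le2L\cos\theta$, then the kernel $(e^{i\theta}X+e^{-i\theta}Y)\,k_j(a-b)$ is positive.*

*Proof.* From (4.3),

$$\frac{X}{2\mathcal C}=1+XY+\frac{a-b}{L}X,\qquad \frac{Y}{2\mathcal C}=1+XY-\frac{a-b}{L}Y .$$

Also $t\,k_j(t)=i\int e^{its}\psi_j'(s)\,ds$. Hence the kernel in question equals

$$2\mathcal C(a,b)\int e^{i(a-b)s}\Big[A(s)(1+XY)+B(s)X+\overline{B(s)}\,Y\Big]ds,$$

where $A=2\psi_j\cos\theta$ and $B=ie^{i\theta}\psi_j'/L$. The hypothesis gives $|B|\le A$.

Fix $s$, and test the integrand against a finite family $(a_l,z_l)$. Put $W_0=\sum z_le^{-ia_ls}$ and $W_1=\sum z_lX(a_l)e^{-ia_ls}$. The result is

$$A\,(|W_0|^2+|W_1|^2)+2\operatorname{Re}\big(B\,\overline{W_1}W_0\big)\ge0 .$$

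So the integral is a positive kernel, and so is its product with $\mathcal C$. ∎

For a smooth function $G$ write $G[a,b]=(G(a)-G(b))/(a-b)$, with $G[a,a]=G'(a)$.

**Lemma 8.** *The kernel $F[a,b]\,\prod_{j=1}^nk_j(a-b)$ is positive.*

*Proof.* We first treat $X^n$ in place of $F$. By (4.3),

$$\frac{X-Y}{a-b}=\frac2L\,\frac{XY}{1+XY}=\frac2L\,(X+Y)\,\mathcal C(a,b).$$

Let $\beta_l=\pi/2-\pi l/n$ for $1\le l\le n-1$. Then $\sum\beta_l=0$ and

$$X-e^{2\pi il/n}Y=e^{-i\beta_l}\big(e^{i\beta_l}X+e^{-i\beta_l}Y\big).$$

List these $n-1$ angles as $\theta_1,\dots,\theta_{n-1}$ in the order $\beta_1,\beta_{n-1},\beta_2,\beta_{n-2},\dots$, and put $\theta_n=0$. Factoring $X^n-Y^n$ gives

$$\frac{X^n-Y^n}{a-b}\prod_{j=1}^nk_j(a-b)=\frac2L\,\mathcal C(a,b)\prod_{j=1}^n\Big[\big(e^{i\theta_j}X+e^{-i\theta_j}Y\big)k_j(a-b)\Big]. \tag{4.4}$$

We check the hypothesis of Lemma 7 for each factor. For $j<n$, let $l=\lceil j/2\rceil\le n/2$. Then $\cos\theta_j=\sin(\pi l/n)\ge2l/n$, and

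$$b_j\le\gamma+4l-2\le(\gamma+2)\,l=2L\cdot\frac{2l}{n}\le2L\cos\theta_j .$$

For $j=n$ we have $2L-b_n=(n-2)(\gamma-2)/2\ge0$. So (4.4) is a product of positive kernels.

Now write $F=G(X^n)$, where $G(r)=(\varepsilon+r)^p$ and $p=q/n\in(0,1]$. Then

$$F[a,b]=G[X^n,Y^n]\,\frac{X^n-Y^n}{a-b}.$$

If $p=1$, the first factor is $1$. If $p<1$, it is

$$G[X^n,Y^n]=\frac{\sin\pi p}{\pi}\int_0^\infty\frac{\lambda^p\,d\lambda}{(\lambda+\varepsilon+X^n)(\lambda+\varepsilon+Y^n)},$$

which is a positive kernel. Multiplying it by (4.4) completes the proof. ∎

**Proposition 9.** *If $\Phi$ is a radial Riesz potential and $f,\Phi f\in\dot H^\sigma_{\rm rad}$, then $\operatorname{Im}Q(f,\Phi f)\le0$.*

*Proof.* For $\delta>0$ let $F_\delta=F/(1+\delta F)$, a bounded smooth function on $\mathbb R$. We have

$$F_\delta[a,b]=\frac{F[a,b]}{(1+\delta F(a))(1+\delta F(b))}.$$

By Lemmas 6 and 8, the continuous kernel $F_\delta[a,b]\,k_\Phi(a-b)$ is positive.

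Let $B_\delta=\mathcal F^{-1}F_\delta\mathcal F$ and $\phi(s)=\Phi(e^s)$. We claim that

$$\operatorname{Im}\int\overline{B_\delta v}\;\phi v\,ds\le0\qquad\text{for all } v\in L^2(\mathbb R). \tag{4.5}$$

Both $B_\delta$ and $\phi$ are bounded, so we may assume $w=\mathcal Fv\in C_c^\infty$. The function

$$J(s)=\frac1{2\pi}\iint F_\delta[a,b]\,e^{i(a-b)s}\,\overline{w(a)}\,w(b)\,da\,db$$

is then Schwartz, and $\overline{B_\delta v}\,v-\bar v\,B_\delta v=-iJ'$. Therefore

$$2\operatorname{Im}\int\overline{B_\delta v}\,\phi v\,ds=\int\phi'J\,ds=-\frac1{2\pi}\iint F_\delta[a,b]\,k_\Phi(a-b)\,\overline{w(a)}\,w(b)\,da\,db\le0 .$$

This proves (4.5).

Take $v=f_\sigma$, so that $\phi v=(\Phi f)_\sigma$. Then (4.5) says

$$\operatorname{Im}\int F_\delta\,\overline{M_\sigma f}\,M_\sigma(\Phi f)\,da\le0.$$

Let $\delta\to0$. Dominated convergence applies by (2.4) and (2.6). ∎

## 5. Proof of Theorem 3

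Let $u_0\in\dot H^\sigma_{\rm rad}$ and $G\in L^1([0,T];\dot H^\sigma_{\rm rad})$, and put

$$u(t)=S(t)u_0-i\int_0^tS(t-t')G(t')\,dt'.$$

We claim that

$$Q(u(T),u(T))+c_0\int_0^T\!\!\int\frac{|u|^2}{|x|^\gamma}\,dx\,dt\le Q(u_0,u_0)+2\int_0^T\operatorname{Im}Q(u,G)\,dt. \tag{5.1}$$

Suppose first that $u_0\in\mathcal D$, and that $G$ is a finite sum of terms $\chi(t)f$ with $\chi$ continuous and $f\in\mathcal D$. Then $u(t)\in\mathcal D$ and $u\in C^1([0,T];\dot H^\sigma)$. Differentiating $Q(u,u)$ and using Proposition 5 gives (5.1).

Such pairs $(u_0,G)$ are dense in $\dot H^\sigma_{\rm rad}\times L^1\dot H^\sigma_{\rm rad}$, and $u\in C([0,T];\dot H^\sigma)$ depends continuously on the pair. The general case follows from the boundedness of $Q$ and Fatou's lemma.

Now take $G=\Phi u$. The last term of (5.1) is nonpositive by Proposition 9. Since $0\le Q(f,f)\lesssim\|f\|_{\dot H^\sigma}^2$, Theorem 3 follows. ∎

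## 6. Proof of Theorem 1

We set up the local theory on $\mathbb R^D$ for any $D\ge d$, so that it also serves for Theorem 2.

The norm $\|\cdot\|_V$ is a supremum of weighted $L^2$ norms, so it is lower semicontinuous on $\dot H^\sigma$. It is translation invariant, so the Littlewood–Paley projections $P_{\le N}$ and $P_{>N}$ are uniformly bounded for it. Put

$$\mathcal N(f_1,f_2,f_3)=\big(V*(f_1\bar f_2)\big)f_3,\qquad \mathcal N(f)=\mathcal N(f,f,f).$$

For $f_j\in\dot H^\sigma$, the Sobolev and Hardy–Littlewood–Sobolev inequalities give $V*(f_1\bar f_2)\in L^{D/\alpha}$. Hence $\mathcal N(f_1,f_2,f_3)\in L^r$ for some $1<r<\infty$.

**Lemma 10.** *For $s\ge0$ and $f_1,f_2,f_3\in\dot H^\sigma$,*

$$\|\mathcal N(f_1,f_2,f_3)\|_{\dot H^s}\le C_s\sum_{j=1}^3\|f_j\|_{\dot H^s}\prod_{l\ne j}\|f_l\|_V .$$

*Proof.* We first show that, for each $j$,

$$\|\mathcal N(f_1,f_2,f_3)\|_2\le\|f_j\|_2\prod_{l\ne j}\|f_l\|_V. \tag{6.1}$$

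By Cauchy–Schwarz, $|V*(f_1\bar f_2)|^2\le(V*|f_1|^2)(V*|f_2|^2)$. This gives the case $j=3$. It also gives

$$\|\mathcal N(f_1,f_2,f_3)\|_2^2\le\|f_2\|_V^2\int(V*|f_1|^2)|f_3|^2=\|f_2\|_V^2\int|f_1|^2\,(V*|f_3|^2).$$

This proves the case $j=1$, and $j=2$ is symmetric. In particular the lemma holds for $s=0$.

Let $s>0$. By Fourier support, $P_N\mathcal N(f_1,f_2,f_3)$ vanishes if every $f_j$ is replaced by $P_{\le N/32}f_j$. Telescoping and (6.1) therefore give

$$\|P_N\mathcal N(f_1,f_2,f_3)\|_2\lesssim\sum_j\|P_{>N/32}f_j\|_2\prod_{l\neq j}\|f_l\|_V .$$

Finally, $\sum_{N\in2^{\mathbb Z}}N^{2s}\|P_{>N/32}f\|_2^2\lesssim_s\|f\|_{\dot H^s}^2$. ∎

Let $\mathcal H$ be the space of functions in $\dot H^\sigma(\mathbb R^D)$ that are invariant under a given subgroup of $O(D)$. Write $\|u\|_{L^2(I;V)}^2=\int_I\|u(t)\|_V^2\,dt$. Let $Z(I)$ be the Banach space of $u\in C(I;\mathcal H)$ for which

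$$\|u\|_{Z(I)}=\|u\|_{L^\infty(I;\dot H^\sigma)}+\|u\|_{L^2(I;V)}<\infty .$$

**Lemma 11.** *Suppose that*

$$\|S(t)f\|_{L^2(\mathbb R;V)}\lesssim\|f\|_{\dot H^\sigma}\qquad\text{for all } f\in\mathcal H. \tag{6.2}$$

*(a) Each $u_0\in\mathcal H$ has a unique maximal $\mathcal H$-valued solution, on an open interval $(T_-,T_+)$.*

*(b) If $\Lambda=\int_0^{T_+}\|u\|_V^2\,dt$ is finite, then $T_+=\infty$. In that case, for each $s\ge0$ with $\|u_0\|_{\dot H^s}<\infty$, we have $\sup_{t\ge0}\|u(t)\|_{\dot H^s}\le e^{C_s\Lambda}\|u_0\|_{\dot H^s}$, and $S(-t)u(t)$ converges in $\dot H^s$ as $t\to\infty$.*

*(c) The data with $\Lambda<\infty$ form an open subset of $\mathcal H$. On it, the map $u_0\mapsto u\in Z([0,\infty))$ is locally Lipschitz.*

*(d) For $u_+\in\mathcal H$ and $T$ large enough, there is a unique solution $u\in Z([T,\infty))$ with $S(-t)u(t)\to u_+$.*

*Proof.* By (6.2) and Minkowski's inequality, the Duhamel operator maps $L^1(I;\mathcal H)$ to $Z(I)$, with a bound independent of $I$.

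Suppose that $\|f\|_{\dot H^\sigma}\le A$ and $\|S(t)f\|_{L^2(I;V)}\le\delta$. Let $t_0$ be a point or an endpoint of $I$, possibly $+\infty$. Consider the map

$$u\longmapsto S(t)f-i\int_{t_0}^tS(t-t')\,\mathcal N(u(t'))\,dt'$$

on the closed set

$$\{u\in Z(I):\ \|u\|_{L^\infty\dot H^\sigma}\le2A,\ \|u\|_{L^2(I;V)}\le2\delta\}.$$

By Lemma 10, the integral term has $Z$-norm $O(A\delta^2)$ and Lipschitz constant $O(\delta^2+A\delta)$. So for $\delta\le\delta_0(A)$ the map is a contraction of this set, and its fixed point is Lipschitz in $f$. If also $\|f\|_{\dot H^s}<\infty$ and $\delta$ is small depending on $s$, then Lemma 10 bounds the Picard iterates in $L^\infty(I;\dot H^s)$. The fixed point then lies in that space too.

Taking $I$ short, or $I=[T,\infty)$ with $T$ large, gives existence in (a) and (d).

Now let $u\in Z(J)$ be any solution, on a bounded or unbounded interval $J$. Then $\mathcal N(u)\in L^1(J;\mathcal H)$. Put $A=1+\|u\|_{Z(J)}$ and take any $\delta\le\delta_0(A)$. By Duhamel's formula, we can split $J$ into finitely many intervals $I_j$, with left endpoints $t_j$, such that both $u$ and $S(t-t_j)u(t_j)$ have $L^2(I_j;V)$ norm at most $\delta/2$. On each $I_j$, the solution $u$ is the fixed point above, and nearby data also satisfy the hypotheses of the contraction. This proves uniqueness and the persistence of $\dot H^s$ regularity on $J$. It also shows that nearby data have solutions in $Z(J)$, with Lipschitz dependence.

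For (b), Lemma 10 gives

$$\|u(t)\|_{\dot H^s}\le\|u_0\|_{\dot H^s}+C_s\int_0^t\|u\|_V^2\,\|u\|_{\dot H^s}\,dt'\qquad(0\le t<T_+).$$

Gronwall's inequality gives the stated bound. Hence $\|\mathcal N(u)\|_{\dot H^s}$ is integrable on $[0,T_+)$, and $S(-t)u(t)$ converges in $\dot H^s$ as $t\to T_+$. If $T_+$ were finite, the case $s=\sigma$ and local existence would extend the solution. So $T_+=\infty$.

Part (c) now follows from the splitting argument with $J=[0,\infty)$. ∎

*Proof of Theorem 1.* Take $D=d$ and $\mathcal H=\dot H^\sigma_{\rm rad}$. By (4.1),

$$\|f\|_V^2=\int\frac{|f|^2}{|x|^\gamma}\,dx\qquad\text{for radial } f. \tag{6.3}$$

The map $u(t)\mapsto\bar u(-t)$ preserves both the free equation and (1.1), so it is enough to consider positive times. Theorem 3 with $\Phi=0$ then gives (6.2).

Let $u$ be the maximal solution and let $0<T<T_+$. For almost every $t$, the function $\Phi(t)=V*|u(t)|^2$ is a radial Riesz potential. By Lemma 10, $\Phi u\in L^1([0,T];\dot H^\sigma)$. Theorem 3 and (6.3) give

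$$\int_0^T\|u(t)\|_V^2\,dt\le C\|u_0\|_{\dot H^\sigma}^2,$$

with $C$ independent of $T$ and $u$. Lemma 11(b) and (c) now give global existence, the bounds, scattering and Lipschitz dependence.

Finally, the solution in Lemma 11(d) extends to all of $\mathbb R$ by what we have just proved. So $u_0\mapsto u_+$ is onto. It is one-to-one by the uniqueness in Lemma 11(d). ∎

## 7. Proof of Theorem 2

Let $\alpha=2$ and $D=d+\ell$.

**(a)** We may assume $\ell\ge1$. Write points as $(x,y)\in\mathbb R^d\times\mathbb R^\ell$. Let $\mathcal H$ consist of the functions in $\dot H^\sigma(\mathbb R^D)$ that are radial in $x$. By Plancherel's theorem,

$$\int\|f(\cdot,y)\|^2_{\dot H^\sigma(\mathbb R^d)}\,dy\le\|f\|^2_{\dot H^\sigma(\mathbb R^D)}.$$

So the form

$$\mathbf Q(f_1,f_2)=\int_{\mathbb R^\ell}Q\big(f_1(\cdot,y),f_2(\cdot,y)\big)\,dy$$

is bounded, Hermitian and nonnegative on $\mathcal H$. We check the three properties used in Sections 5 and 6.

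*The dispersive term.* The functions $f\in\mathcal H$ with $\hat f\in C_c^\infty((\mathbb R^d\setminus\{0\})\times\mathbb R^\ell)$ are dense in $\mathcal H$, and their slices $f(\cdot,y)$ lie in $\mathcal D$. For such $f$, the number $\mathbf Q(f,-\Delta_yf)=\sum_j\mathbf Q(\partial_{y_j}f,\partial_{y_j}f)$ is real. Proposition 5 therefore gives

$$2\operatorname{Im}\mathbf Q(f,-\Delta f)\le-c_0\iint\frac{|f|^2}{|x|^{\gamma}}\,dx\,dy .$$

*The potential term.* For $h>0$ we have the following identity on $\mathbb R^d$:

$$(|x|^2+h^2)^{-\gamma/2}=|x|^{-\gamma}*\eta_h,\qquad \eta_h(x)=c_{d,\gamma}\,h^{d-\gamma}(|x|^2+h^2)^{\gamma/2-d},$$

with $c_{d,\gamma}>0$. It is the Euler–Lagrange equation of the Hardy–Littlewood–Sobolev optimizer [12].

Let $f\in\mathcal H$ with $\|f\|_V<\infty$, and let $\Phi=V*|f|^2$ on $\mathbb R^D$. By Tonelli's theorem,

$$\Phi(\cdot,y)=|x|^{-\gamma}*\rho_y,\qquad \rho_y=\int\eta_{|y-y'|}*|f(\cdot,y')|^2\,dy',$$

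where the convolutions are in $x$. The function $\rho_y$ is nonnegative and radial, and $\int|x|^{-\gamma}\rho_y\,dx=\Phi(0,y)<\infty$. Thus each slice of $\Phi$ is a radial Riesz potential. By Lemma 10, $\Phi f\in\mathcal H$. Applying Proposition 9 for almost every $y$ gives $\operatorname{Im}\mathbf Q(f,\Phi f)\le0$.

*Control of the norm.* Since $V(x,y)\le|x|^{-\gamma}$, formula (4.1) with $\rho=\int|f(\cdot,y)|^2dy$ gives

$$\|f\|_V^2\le\iint\frac{|f|^2}{|x|^{\gamma}}\,dx\,dy\qquad\text{for } f\in\mathcal H.$$

With these three facts, the proofs of (5.1) and of Theorem 1 apply unchanged, with $\mathbf Q$ in place of $Q$.

**(b)** By part (a), Lemma 11(b) and (c), and time reversal, it suffices to prove (6.2) on all of $\dot H^\sigma(\mathbb R^D)$.

Let $p=2D/(D-2)$, and recall that $\sigma=\gamma/2-1>0$. For any ball $B$ of radius $R$, the Hölder and Bernstein inequalities give

$$R^{-\gamma/2}\|P_Nf\|_{L^2(B)}\lesssim\min\big\{(NR)^{-\sigma},\,(NR)^{(D-\gamma)/2}\big\}\,N^\sigma\|P_Nf\|_{L^p}.$$

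Decompose the integral defining $V*|f|^2$ into dyadic annuli and apply Schur's test. This gives

$$\|f\|_V^2\lesssim\sum_{N\in2^{\mathbb Z}}N^{2\sigma}\|P_Nf\|_{L^p}^2 .$$

The endpoint Strichartz estimate $\|e^{it\Delta}f\|_{L^2_tL^p_x}\lesssim\|f\|_2$ of Keel and Tao [9], applied to each $P_Nf$, now yields (6.2). ∎

## References

1. M. Beceanu, Q. Deng, A. Soffer, Y. Wu, *Large global solutions for nonlinear Schrödinger equations III, energy-supercritical cases*, preprint, 2019.
2. J. Bourgain, *Problems in Hamiltonian PDE's*, Geom. Funct. Anal., Special Volume (2000).
3. K. Buck, A. Carballeira, J. Gómez-Serrano, J. Shi, *Blow-up for energy supercritical defocusing nonlinear Schrödinger equations in dimensions three, four and five*, arXiv:2609.23685.
4. M. Cadiot, A. D. Ionescu, S. Palasek, *Finite-time blow-up for the real-valued defocusing energy-supercritical NLW*, arXiv:2610.06678.
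5. M. Colombo, S. Haffter, *Global regularity for the nonlinear wave equation with slightly supercritical power*, Anal. PDE 16 (2023).
6. R. L. Frank, P. Ivanisvili, *A counterexample to the Kato conjecture for positive commutators*, arXiv:2608.07805.
7. J. Ginibre, G. Velo, *Scattering theory in the energy space for a class of Hartree equations*, Contemp. Math. 263 (2000).
8. T. Kato, *Positive commutators $i[f(P),g(Q)]$*, J. Funct. Anal. 96 (1991).
9. M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
10. C. E. Kenig, F. Merle, *Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications*, Amer. J. Math. 133 (2011).
11. R. Killip, M. Visan, *Energy-supercritical NLS: critical $\dot H^s$-bounds imply scattering*, Comm. Partial Differential Equations 35 (2010).
12. E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).
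13. E. H. Lieb, M. Loss, *Analysis*, 2nd ed., Amer. Math. Soc., 2001.
14. Z. Ma, C. Miao, M. Rosenzweig, J. Zheng, *Global well-posedness and scattering for mass-critical Hartree equation*, arXiv:2609.28454.
15. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On blow up for the energy super critical defocusing nonlinear Schrödinger equations*, Invent. Math. 227 (2022).
16. C. Miao, G. Xu, L. Zhao, *Global well-posedness and scattering for the energy-critical, defocusing Hartree equation in $\mathbb R^{1+n}$*, Comm. Partial Differential Equations 36 (2011). For the radial case see arXiv:0704.0665.
17. C. Miao, J. Zhang, J. Zheng, *The defocusing energy-critical wave equation with a cubic convolution*, arXiv:1209.3096.
18. K. Nakanishi, *Energy scattering for Hartree equations*, Math. Res. Lett. 6 (1999).
19. A. Soffer, *Monotonic local decay estimates*, arXiv:1110.6549.
20. E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton Univ. Press, 1970.
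21. M. Struwe, *Global well-posedness of the Cauchy problem for a super-critical nonlinear wave equation in two space dimensions*, Math. Ann. 350 (2011).
22. T. Tao, *Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data*, J. Hyperbolic Differ. Equ. 4 (2007).
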